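\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\ii{\sqrt{-1}}
\newcommand\BA{\mathbf A}
\newcommand\BG{\mathbf G}
\newcommand\BI{\mathbf I}
\newcommand\BL{\mathbf L}
\newcommand\BM{\mathbf M}
\newcommand\BN{\mathbf N}
\newcommand\BP{\mathbf P}
\newcommand\BT{\mathbf T}
\newcommand\BX{\mathbf X}
\newcommand\BY{\mathbf Y}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\fx{\mathfrak x}
\newcommand\tp{{\mathrm T}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\nn[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
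\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Block matrices with arbitrary correlations]{Universality of random block matrices with arbitrary correlations and finite variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nguyen and O'Rourke proved the circular law for matrices made of iid $d\times d$ blocks whose entries are uncorrelated and have $2+\eta$ moments. We show that for every centered block distribution with finite variance, the empirical spectral distribution converges almost surely to a Brown measure that depends only on the covariance. The distribution may be discrete, the covariance may be singular, and blocks in transposed positions may be correlated. As a consequence, the spectral distribution of any noncommutative polynomial in independent iid matrices, their adjoints, and Wigner matrices converges to the Brown measure of its free limit, with no density assumption. This covers Bernoulli matrices and answers a question of Han. The proof rests on a Littlewood--Offord theory for null vectors with coordinates in a matrix algebra.
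\end{abstract}

\maketitle

\section{Introduction}

Let $\BM$ be an $n\times n$ complex matrix with eigenvalues $\lambda_1(\BM),\dots,\lambda_n(\BM)$ and singular values $\sigma_1(\BM)\ge\dots\ge\sigma_n(\BM)$. We associate to it the measures
$$\mu_{\BM}:=\frac1n\sum_{i=1}^n\delta_{\lambda_i(\BM)},\qquad \nu_{\BM}:=\frac1n\sum_{i=1}^n\delta_{\sigma_i(\BM)},$$
and call $\mu_\BM$ its \emph{empirical spectral distribution} (ESD). Its spectral and Hilbert--Schmidt norms are written $\|\BM\|$ and $\|\BM\|_2$.

Suppose the entries of $\BX_n$ are iid with mean zero and variance one. According to the circular law, the ESD of $n^{-1/2}\BX_n$ tends to the uniform measure $\mu_{\rm circ}$ on the unit disk. After work of Girko \cite{G}, Bai \cite{B} and many others (see \cite{BC}), Tao and Vu \cite{TV} proved this with no further hypothesis. Their theorem also allows one to add to $\BX_n$ a deterministic matrix of rank $o(n)$ and Hilbert--Schmidt norm $O(n)$.

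In response to a question of Tao, Nguyen and O'Rourke replaced the scalar entries by blocks with internal dependence. Up to a permutation of the basis, their main theorem is the following.

\begin{theorem}[Nguyen--O'Rourke, \cite{NO}]\label{thm:NO}
Let $\xi$ be a random $d\times d$ matrix whose entries have mean zero, variance $1/d$ and a finite moment of order $2+\eta$ for some $\eta>0$. Suppose $\E\xi_{st}\overline{\xi_{uv}}=0$ for $(s,t)\ne(u,v)$. Let $\BX_n$ be the $n\times n$ corner of an infinite array of iid copies of $\xi$. Let $\BN_n$ be deterministic, with $\|\BN_n\|_2=O(n)$ and $\rank\BN_n=O(n^{1-\eps})$ for some $\eps>0$. Then the ESD of $n^{-1/2}(\BX_n+\BN_n)$ converges almost surely to $\mu_{\rm circ}$.
\end{theorem}

Correlated entries were left open in \cite{NO}, where a simulation suggests that the limit is then no longer uniform. Alt and Kr\"uger \cite{AK} later treated correlated matrices under nondegeneracy, moment and smoothness hypotheses.

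When the covariance of a block may be singular, the problem contains that of finding the limiting ESD of a polynomial in several random matrices. Belinschi, \'Sniady and Speicher \cite{BSS} conjectured that this limit is the Brown measure of the corresponding polynomial in free variables. Cook, Guionnet and Husson \cite{CGH} proved this for quadratic polynomials in Ginibre matrices, and Han \cite{H1} for all degrees. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} settled the case of GUE matrices. The most general entry distributions treated so far appear to be those of the next result.

\begin{theorem}[Han, \cite{H2}]\label{thm:han}
Consider a fixed polynomial in independent normalized Wigner matrices, or in independent normalized iid matrices and their adjoints. If the entries have bounded densities on $\R$ or on $\C$ and a finite moment of order $2+\eta$, then its ESD converges in probability to the Brown measure of the free limit.
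\end{theorem}

Han \cite[Question 1.8]{H1} asked whether distributions without a density, such as the Bernoulli distribution, can be handled. As he explains, one then has to overcome algebraic and arithmetic obstructions to invertibility at the same time.

\section{Universality of random block matrices}

We determine the limiting ESD for all centered block distributions of finite variance. The result contains Theorems \ref{thm:NO} and \ref{thm:han}.

\subsection{Brown measures}
Let $y$ belong to a von Neumann algebra with a faithful normal tracial state $\tau$. Its \emph{Brown measure} \cite{Br} is the unique compactly supported probability measure $\mu_y$ with
$$\int\log|\lambda-z|\,d\mu_y(\lambda)=\tau(\log|y-z|)=:U_y(z),\qquad z\in\C.$$
For a matrix this is the ESD. Matrices of operators are always given the normalized trace. See \cite{NS} for free semicircular and circular families.

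\subsection{Polynomials in random matrices}
We first state the application to polynomials. An \emph{iid matrix} is the $n\times n$ corner of an infinite array of iid complex variables of mean zero and variance one. A \emph{Wigner matrix} is the corner of an infinite Hermitian array with independent entries on and above the diagonal. Its diagonal entries are iid with finite variance. The entries above the diagonal are iid with mean zero and variance one, and are either real or not supported on a line in $\C$.

\begin{theorem}[Universality for polynomials]\label{thm:poly}
Let $\BY_1,\dots,\BY_k$ be independent, each an iid matrix or a Wigner matrix. Let $y_1,\dots,y_k$ be $*$-free, with $y_j$ standard circular or standard semicircular accordingly. For every polynomial $P$ in $k$ noncommuting variables and their adjoints, the ESD of $P(n^{-1/2}\BY_1,\dots,n^{-1/2}\BY_k)$ converges almost surely to the Brown measure of $P(y_1,\dots,y_k)$.
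\end{theorem}

\subsection{Random block matrices}
Write $M_d$ for the space of complex $d\times d$ matrices.

\begin{definition}[Condition {\bf C1}]\label{def:C1}
Let $(\xi,\xi')$ be a centered, square integrable random element of $M_d\times M_d$, and let $\cS$ be the real linear span of its support. Let $(x_{ij})_{i,j\ge1}$ be random elements of $M_d$, and let $\BX_n:=(x_{ij})_{i,j=1}^n$. We say that $\{\BX_n\}$ satisfies condition {\bf C1} if the following hold.
\begin{enumerate}[(i)]
\item The pairs $(x_{ij},x_{ji})$, $i<j$, are iid copies of $(\xi,\xi')$. The $x_{ii}$ are iid, square integrable, and independent of these pairs.
\item $\E\,\xi\otimes\overline{\xi}=\E\,\xi'\otimes\overline{\xi'}$ and $\E\,\xi\otimes\xi'=\E\,\xi'\otimes\xi$.
\item $\cS$ is invariant under $(x,x')\mapsto(x',x)$, and $(x_{11},x_{11})\in\cS$ almost surely.
\end{enumerate}
Deterministic block matrices $\BN_n=(N_{ij})_{i,j=1}^n$ are \emph{admissible} if $\rank\BN_n=o(n)$, $\|\BN_n\|_2=O(n)$, and $(N_{ij},N_{ji})\in\cS+\ii\,\cS$ for all $i,j$.
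\end{definition}

Conditions (ii) and (iii) ask that the two sides of the diagonal look alike. They hold automatically when all the $x_{ij}$ are iid copies of \emph{any} centered square integrable $\xi$. In that case $\cS=\cS_0\times\cS_0$, where $\cS_0$ is the real span of the support of $\xi$.

Let $\fx=(\fx_{st})_{s,t=1}^d$ be a matrix of complex linear combinations of free semicircular variables with
\begin{equation}\label{eq:cov}
\tau(\fx_{st}\fx_{uv}^*)=\E\,\xi_{st}\overline{\xi_{uv}},\qquad \tau(\fx_{st}\fx_{uv})=\E\,\xi_{st}\xi'_{uv}.
\end{equation}
These numbers determine the $*$-distribution of $\fx$. We construct $\fx$ in Appendix \ref{app}.

\begin{theorem}[Universality for random block matrices]\label{thm:main}
Let $\{\BX_n\}$ satisfy condition {\bf C1}, let $\{\BN_n\}$ be admissible, and let $a\in M_d$. Then the ESD of
$$\BM_n:=\BI_n\otimes a+\frac1{\sqrt n}(\BX_n+\BN_n)$$
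converges almost surely to the Brown measure of $a+\fx$.
\end{theorem}

\begin{corollary}
Theorem \ref{thm:NO} remains true without the moment of order $2+\eta$, and with the rank hypothesis weakened to $\rank\BN_n=o(n)$.
\end{corollary}

Indeed, in that setting no nonzero complex linear form in $\xi$ vanishes almost surely. So $\cS+\ii\,\cS=M_d\times M_d$, and the blocks of $\BN_n$ are unrestricted. The operator $\fx$ is the same as for the complex Ginibre ensemble, so the limit is $\mu_{\rm circ}$.

\subsection{Least singular value bound}
The main work lies in the following estimate.

\begin{theorem}[Least singular value bound]\label{thm:lsv}
Under the hypotheses of Theorem \ref{thm:main}, the following holds for almost every $z\in\C$. For all $B,K>0$ there is $A>0$ such that
$$\P\big(\sigma_{dn}(\BM_n-z\BI)\le n^{-A},\ \|\BX_n\|_2\le Kn\big)=O(n^{-B}).$$
\end{theorem}

For entries with bounded densities, the bounds of \cite{H1,H2} hold at every shift outside an explicit finite set. Our argument discards a null set of shifts, which is harmless for Theorem \ref{thm:main}.

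\subsection{Overview}
Section \ref{sec:LO} contains anti-concentration and counting estimates. Section \ref{sec:approach} reduces Theorem \ref{thm:lsv} to irreducible coefficients and states two theorems on null vectors. These are proved in Section \ref{sec:steps} and applied in Section \ref{sec:lsv}. Theorems \ref{thm:main} and \ref{thm:poly} are proved in Section \ref{sec:univ}.

Several ideas come from earlier work. The reduction by a composition series, and the comparison of $\dim F$ with $\dim(E\cap F)$ in Section \ref{sec:steps}, are due to Han \cite{H1}. Pairing the matrix with its transpose, and testing its inverse by traces, appear in \cite{H2}. Perturbations compatible with the coefficients, and a genericity argument in $z$, appear in \cite{CKMYZ}. Our arithmetic step adapts the least common denominator method of Rudelson and Vershynin \cite{RV}, with the random rounding of \cite{L,LTV} and Vershynin's restriction to few columns \cite{V}. We decouple as in \cite{CTV,NO}, and treat intermediate singular values by the scheme of \cite{TV}.

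The main new point is that null vectors, normalized over the coefficient algebra, spread over all \emph{real} directions of that algebra. The size of a net then matches the small ball probability closely enough to detect arithmetic structure. Section \ref{sec:lsv} passes from linear forms to determinants by randomizing one argument of a multilinear form at a time.

\subsection{Notation}
Throughout, $n$ is large, and convergence of measures is weak convergence. The constants $C,c>0$ may change from line to line. They may depend on the distributions, on $a,z,K$, and on parameters declared fixed, but never on the mesh $\delta$. We write $[n]=\{1,\dots,n\}$, and $P_F$ for the orthogonal projection onto $F$. Bases and maximizers are always chosen measurably.

\section{The Littlewood--Offord problem with matrix coefficients}\label{sec:LO}

Let $\cA$ be $M_p$ or $M_p\oplus M_p$. We regard it as a real Euclidean space of dimension $m$, with $\ip xy=\operatorname{Re}\tr(x^*y)$ and norm $|x|$. Subspaces, spans and dimensions in $\cA$ and $\cA^n$ are real. Let $\zeta^+,\zeta^-$ be centered square integrable random elements of $\cA$ whose supports span the same subspace $\cT$. We assume that
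\begin{equation}\label{eq:gen}
\text{the products of one or more elements of $\cT$ span $\cA$ over $\R$.}
\end{equation}
In particular, $\cT x=0$ or $x\cT=0$ implies $x=0$.

Let $\tilde\zeta^\pm$ be the difference of two independent copies of $\zeta^\pm$. Fix $R\ge1$ so large that the supports of $\chi^\pm:=\tilde\zeta^\pm\mathbf 1_{\{|\tilde\zeta^\pm|\le R\}}$ both span $\cT$. Put
$$\psi(\theta,x):=\min_\pm\big(\E\sin^2\ip\theta{\chi^\pm x}\big)^{1/2}\in[0,1].$$
Since $\ip\theta{\chi x}=\ip{\theta x^*}\chi$, we have
\begin{equation}\label{eq:low}
\psi(\theta,x)\ge c|P_\cT(\theta x^*)|\qquad\text{if }R|\theta||x|\le1.
\end{equation}
The right side vanishes only if $\theta\perp\cT x$. For $w\in\cA^n$ and $H\subset[n]$, define
$$\nn w_H^2:=\frac1n\sum_{j\in H}|w_j|^2,\qquad \Psi_{w,H}(\theta)^2:=\frac1n\sum_{j\in H}\psi(\theta,w_j)^2,$$
omitting $H$ when $H=[n]$. The triangle inequality gives
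\begin{equation}\label{eq:lip}
|\Psi_{w,H}(\theta)-\Psi_{w',H}(\theta')|\le R|\theta-\theta'|\,\nn w+R|\theta'|\,\nn{w-w'}.
\end{equation}
For a subspace $F$, let $\Sigma_r(F):=\{\theta\in F:r\le|\theta|\le2r\}$. As $|\sin kt|\le k|\sin t|$ for positive integers $k$,
\begin{equation}\label{eq:shell}
\Psi_{w,H}\ge\kappa\text{ on }\Sigma_r(F)\quad\Longrightarrow\quad\Psi_{w,H}(\theta)\ge\frac{\kappa|\theta|}{2r}\ \text{ for }\theta\in F,\ |\theta|\le2r.
\end{equation}

In the next two lemmas the $\zeta_j$ are independent, and each is distributed as one of $\zeta^\pm,\tilde\zeta^\pm$.

\begin{lemma}\label{lem:fourier}
Let $S=\sum_{j\in H}\zeta_jw_j$, and let $g$ be a standard Gaussian vector in a subspace $F$. For all $y\in\cA$ and $\delta>0$,
$$\E\exp\Big(-\frac{|P_F(S-y)|^2}{2\delta^2}\Big)\le\E\exp\Big(-n\Psi_{w,H}\Big(\frac g{2\delta}\Big)^2\Big).$$
\end{lemma}

\begin{proof}
We have $|\E e^{2\ii\ip\theta{\zeta^\pm x}}|^2=\E e^{2\ii\ip\theta{\tilde\zeta^\pm x}}=1-2\E\sin^2\ip\theta{\tilde\zeta^\pm x}$. Hence
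\begin{equation}\label{eq:char}
|\E e^{2\ii\ip\theta{\zeta_jx}}|\le e^{-\psi(\theta,x)^2}.
\end{equation}
Now use $e^{-|P_Fv|^2/2\delta^2}=\E e^{\ii\ip gv/\delta}$ and independence.
\end{proof}

\begin{lemma}\label{lem:crude}
There is $c_0>0$ such that $\P(|\sum_j\zeta_jv_j-y|>c_0)\ge c_0$ whenever $y,v_j\in\cA$ and $\sum_j|v_j|^2\ge1/16$.
\end{lemma}

\begin{proof}
By scaling we may assume $\sum|v_j|^2=1/16$. For an orthonormal basis $(e_k)$ of $\cA$, the form $\sum_k|P_\cT(e_kx^*)|^2$ is positive definite in $x$. By \eqref{eq:low} and \eqref{eq:char}, the characteristic function of $\sum\zeta_jv_j$ has modulus at most $e^{-c}$ at one of the points $2e_k/R$. If the assertion failed, this modulus would be at least $1-4c_0$.
\end{proof}

Let $\Lambda_\delta\subset\cA$ be the lattice $\delta\mathbb Z^m$ with respect to some orthonormal basis. The next lemma shows that $\psi(\theta,\cdot)$ is small at few lattice points.

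\begin{lemma}\label{lem:count}
Fix $r>0$. If $|\theta|\ge r$, $0<\delta\le1$ and $\delta|\theta|\le\alpha\le1$, then
$$\sum_{x\in\Lambda_\delta}\exp\big(-|x|^2-\alpha^{-2}\psi(\theta,x)^2\big)\le C\alpha\delta^{-m}.$$
\end{lemma}

\begin{proof}
We may treat the two signs in $\psi$ separately. Write $\ip\theta{\chi x}=\ip\omega x$ with $\omega=\chi^*\theta$. We have $|\omega|\le R|\theta|$, and $\E|\omega|^2\ge c|\theta|^2$ by \eqref{eq:gen}. So $|\omega|\ge c|\theta|$ with probability at least $c$. By Jensen's inequality conditioned on this event, it suffices to bound
$$\sum_{x\in\Lambda_\delta}\exp\big(-|x|^2-c\alpha^{-2}\sin^2\ip\omega x\big)$$
for a fixed $\omega$ with $c|\theta|\le|\omega|\le R|\theta|$.

Some coordinate of $\omega$ has modulus $b\ge c r$, and $b\delta\le R\alpha$. Sum first over the corresponding coordinate $t$ of $x$, splitting $\R$ into intervals of length $\pi/b$. On each interval the factor containing the sine sums to $O(1+\alpha/(b\delta))=O(\alpha/(b\delta))$. The maxima of $e^{-t^2}$ on the intervals sum to $O(1+b)=O(b)$. The remaining coordinates contribute $O(\delta^{1-m})$.
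\end{proof}

\section{Singularity of block matrices: the approach to Theorem \ref{thm:lsv}}\label{sec:approach}

\subsection{Reduction to irreducible coefficients}
For $z$ outside the spectrum of $a$, set $b=(z-a)^{-1}$. By condition (iii), the two coordinate projections of $\cS$ are the same space $\cS_0$. Take a maximal chain of complex subspaces of $\C^d$ invariant under $b\cS_0$. In an adapted basis, all elements of $b\cS_0$ are block upper triangular.

Let $\pi$ denote the map to one of the diagonal blocks, of size $p$. By Burnside's theorem, either $\pi(b\cS_0)=0$, or the nonempty products of its elements span $M_p$ over $\C$. In the second case set
$$\cT:=\{(\pi(bx),\pi(bx')^\tp):(x,x')\in\cS\},$$
and let $\cA$ be the \emph{real} span of the nonempty products of elements of $\cT$. Both $\cT$ and $\cA$ are invariant under the complex linear anti-automorphism $(y_1,y_2)^\sharp:=(y_2^\tp,y_1^\tp)$.

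\begin{lemma}\label{lem:generic}
For almost every $z$, each such $\cA$ is of one of the following types:
\begin{enumerate}[\rm(I)]
\item $\cA=M_p\oplus M_p$;
\item $\cA=\{(y,JyJ^{-1}):y\in M_p\}$, where $J$ is invertible and $J^\tp=\pm J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex algebra $\mathcal B=\cA+\ii\,\cA$ projects onto both copies of $M_p$. As $M_p$ is simple, $\mathcal B$ is either $M_p\oplus M_p$ or the graph of an automorphism $y\mapsto JyJ^{-1}$. In the latter case, invariance under $\sharp$ shows that $J^\tp J^{-1}$ is central, whence $J^\tp=\pm J$. It remains to show that $\cA=\mathcal B$ for almost every $z$.

Fix a real basis of $\cS$. Let $W(z)$ range over the countably many nonempty products of the matrices $\diag(bx,(bx')^\tp)$, with $(x,x')$ in this basis. Each $W$ is a rational function of $z$ that vanishes at infinity.

Suppose $\cA\ne\mathcal B$ at $z$. Then $\mathcal I=\cA\cap\ii\,\cA$ is a proper ideal of $\mathcal B$, and $\mathcal B/\mathcal I$ is the complexification of $\cA/\mathcal I$. Thus left multiplication by an element of $\cA$ acts on $\mathcal B/\mathcal I$ by a real matrix. The images of the $W(z)$ span $\mathcal B/\mathcal I$, which has a unit, so one of them acts with nonzero trace. It therefore has an eigenvalue $\lambda\ne0$, and also the eigenvalue $\bar\lambda$. Both are eigenvalues of $W(z)$ itself, since an algebra homomorphism cannot enlarge the nonzero spectrum. So $W(z)\otimes W(z)$ has the positive eigenvalue $|\lambda|^2$.

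Consider the semialgebraic set of pairs $(z,t)$ with $t>0$ and $\det(t-W(z)\otimes W(z))=0$. For fixed $t$, the determinant is rational in $z$ with a nonzero limit at infinity, so it has finitely many zeros. The set therefore has real dimension at most one, and its projection to the $z$-plane is null.
\end{proof}

Fix $z$ as in the lemma. After discarding a countable set, we may also assume that almost surely $z$ is not an eigenvalue of any $\BM_n$ or of any of its principal submatrices. After a change of basis in $\C^d$ and a permutation,
\begin{equation}\label{eq:tri}
(\BI_n\otimes b)(z\BI-\BM_n)
\end{equation}
is block upper triangular with at most $d$ diagonal blocks. Each of these is the identity or has the form
$$\BL=\BI-\gamma\big(\pi(bx_{ij})+\pi(bN_{ij})\big)_{i,j=1}^n,\qquad\gamma=n^{-1/2},$$
with $\pi$ as in Lemma \ref{lem:generic}. Almost surely $\BL$ is invertible, and so is each minor obtained by deleting block row and block column $i$.

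Put $Z_{ij}=(\pi(bx_{ij}),\pi(bx_{ji})^\tp)\in\cT$, and define $\hat N_{ij}$ from $\BN_n$ in the same way. Admissibility and Lemma \ref{lem:generic} give $\hat N_{ij}\in\cT+\ii\,\cT\subset\cA$. The pair $(\BL,\BL^\tp)$ is thus an $n\times n$ matrix over $\cA$:
$$\cL=1-\gamma(Z+\hat N),\qquad\cL_{ji}=\cL_{ij}^\sharp,\qquad\dim(\hat N\cA^n)=o(n).$$
In type (II) we identify $\cA$ with $M_p$ through the first component, so that $\cL=\BL$ and $y^\sharp=J^{-1}y^\tp J$. In both types Section \ref{sec:LO} applies, with $\zeta^+=Z_{12}$ and $\zeta^-=Z_{21}$.

\subsection{Null frames}
Fix $K$, and let $\cE$ be the event $\|\BL\|_2^2\le Kn$. Let $Y\subset\cA^n$ be a deterministic subspace of dimension at most $2pm$.

\begin{definition}
A vector $w\in\cA^n$ is a \emph{frame} if $\frac1n\sum_jw_j^*w_j=1$. In particular $\nn w^2\le m$. A vector $w$ is \emph{$(\eps,Y)$-null} if $\cL w$ agrees with some element of $Y$ in all but at most $\eps n$ coordinates.
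\end{definition}

We show first that null frames spread in all directions, and then that they have no arithmetic structure.

\begin{theorem}[Step 1]\label{thm:step1}
There are $\eps,r,\kappa>0$ such that on $\cE$, outside an event of probability $O(e^{-cn})$, every $(\eps,Y)$-null frame $w$ satisfies $\Psi_w\ge\kappa$ on $\Sigma_r(\cA)$.
\end{theorem}

\begin{theorem}[Step 2]\label{thm:step2}
For each fixed $A>0$ there is $\eps'>0$ such that on $\cE$, outside an event of probability $O(e^{-cn})$, every $(\eps',Y)$-null frame $w$ satisfies
$$\Psi_{w,H}(\theta)>n^{-1/8}\qquad\text{whenever }|H|\ge\frac n{4p}\text{ and }r\le|\theta|\le n^A.$$
\end{theorem}

The bounds are uniform in $Y$, and in $\hat N$ subject to a given $o(n)$ bound on its rank. The proofs use only that $1/2\le\gamma\sqrt n\le1$, so both theorems also apply to the minors above.

\section{Singularity of block matrices: proofs of Theorems \ref{thm:step1} and \ref{thm:step2}}\label{sec:steps}

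\subsection{Approximation and individual probabilities}

\begin{lemma}[Rounding]\label{lem:round}
Let $0<\delta\le1$, let $E\subset\cA$ be a subspace, and form $\Lambda_\delta$ from a basis extending one of $E$. There are a constant $C_1$ and deterministic sets $\mathcal N_I\subset Y$, $I\subset[n]$, of size at most $(C\sqrt n/\delta)^{2pm}$, with the following property. On $\cE$, for each $(\eps,Y)$-null $w$ with $\nn w^2\le m$, there are $u\in\Lambda_\delta^n$, a set $I$ with $|I^c|\le\eps n$, and $y\in\mathcal N_I$, such that
\begin{gather*}
\max_j|u_j-w_j|\le\delta\sqrt m,\qquad\nn u^2\le4m,\qquad\nn{\cL u-y}_I\le C_1\delta,\\
\#\{j:u_j\notin E\}\le3\sum_j\min\{1,\,m\dist(w_j,E)/\delta\}.
\end{gather*}
\end{lemma}

\begin{proof}
Round the real coordinates of $w$ independently to adjacent multiples of $\delta$, preserving their means. The errors are uncorrelated, so the mean of $\nn{\cL(u-w)}^2$ is at most $C\delta^2\|\BL\|_2^2/n\le C\delta^2$. The probability that $u_j\notin E$ is at most $m\dist(w_j,E)/\delta$. By Markov's inequality, some outcome satisfies both the last assertion and $\nn{\cL(u-w)}\le C\delta$.

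Finally, $\cL w$ agrees on a suitable $I$ with some $y'\in Y$, and $\nn{y'}_I\le\|\BL\|\,\nn w\le C\sqrt n$. Let $\mathcal N_I$ be a $\delta$-net of this ball of $Y$ for the seminorm $\nn\cdot_I$.
\end{proof}

\begin{lemma}\label{lem:ball}
Fix $r,\kappa,A>0$, $0<\lambda<1/3$, and a subspace $F\subset\cA$ of dimension $f$. Let $r\le D\le n^A$ and $n^{-1/4}/D\le\delta\le1$. Suppose that $|I^c|\le\lambda n$, $\nn u^2\le4m$, and
$$\Psi_{u,I}\ge\kappa\text{ on }\Sigma_r(F),\qquad\Psi_{u,I}(\theta)\ge\tfrac12n^{-1/8}\text{ for }\theta\in F,\ r\le|\theta|<D.$$
Then for every $y\in\cA^n$, conditionally on the $Z_{ij}$ with $(i,j)\notin I\times I$,
$$\P\big(\nn{\cL u-y}_I\le C_1\delta\big)\le C^n\delta^{f(1-3\lambda)n}.$$
\end{lemma}

\begin{proof}
There is a set $T\subset I$ with $|T|\le2\lambda n$ and
$$\Psi_{u,T}(\theta)^2\ge\lambda\Psi_{u,I}(\theta)^2-n^{-1/3}\qquad\text{for all }|\theta|\le2n^A.$$
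Indeed, keep each index of $I$ independently with probability $\lambda$. Apply Hoeffding's inequality at the $n^{O(1)}$ points of an $n^{-1}$-net, and extend to all $\theta$ by \eqref{eq:lip}.

Condition on everything except the pairs $(Z_{ij},Z_{ji})$ with $i\in I\setminus T$ and $j\in T$. The coordinates $(\cL u-y)_i$, $i\in I\setminus T$, become independent. Let $g$ be standard Gaussian in $F$, and put $\theta=\gamma g/(2\delta)$. By Lemma \ref{lem:fourier},
$$\E\exp\big(-|(\cL u-y)_i|^2/2\delta^2\big)\le\E\exp\big(-n\Psi_{u,T}(\theta)^2\big).$$
For $|\theta|\le r$, \eqref{eq:shell} gives $n\Psi_{u,T}(\theta)^2\ge c|g|^2/\delta^2$, so this range contributes $O(\delta^f)$. For $r\le|\theta|<D$ we have $n\Psi_{u,T}(\theta)^2\ge\lambda n^{3/4}/4-n^{2/3}\ge\sqrt n$. The range $|\theta|\ge D$ requires $|g|\ge2n^{1/4}$. Since $\delta\ge n^{-A-1}$, the total is $O(\delta^f)$. Multiply over the at least $(1-3\lambda)n$ indices in $I\setminus T$, and apply Markov's inequality.
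\end{proof}

\subsection{Proof of Theorem \ref{thm:step1}}
The set $\mathcal P$ of probability measures on $\cA$ with second moment at most $m$ is weakly compact. It contains $\rho_w:=\frac1n\sum_j\delta_{w_j}$ for every frame $w$.

Fix $\rho\in\mathcal P$. Let $E$ be the span of its support, and let $F$ be the span of $\cT E$. Choose finitely many points $x_l$ of the support that span $E$, and choose $r>0$ with $2rR|x_l|\le1$ for all $l$. No $\theta\in\Sigma_r(F)$ is orthogonal to every $\cT x_l$. So by \eqref{eq:low}, $\int\psi(\theta,x)^2d\rho(x)>0$ on $\Sigma_r(F)$. This integral is jointly continuous in $\theta$ and in the measure. Hence there are $\kappa>0$ and a neighborhood $\mathcal U_0$ of $\rho$ such that
\begin{equation}\label{eq:local}
\Psi_w\ge3\kappa\text{ on }\Sigma_r(F)\qquad\text{whenever }\rho_w\in\mathcal U_0.
\end{equation}
If $E=\cA$, then $F=\cA$ by \eqref{eq:gen}, and \eqref{eq:local} has the desired form.

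For $E\ne\cA$ we shall find $\eps>0$ and a neighborhood $\mathcal U$ of $\rho$, independent of $n$ and $Y$, such that
\begin{equation}\label{eq:exclude}
\P\big(\cE\text{ holds and some $(\eps,Y)$-null frame $w$ has }\rho_w\in\mathcal U\big)=O(e^{-cn}).
\end{equation}
The theorem then follows by taking a finite subcover of $\mathcal P$, and using \eqref{eq:shell} to pass to the smallest $r$.

\medskip\noindent{\bf Case 1} ($F\subset E$). By \eqref{eq:gen}, $E$ is a proper left ideal. So $Eq=0$ for some nonzero orthogonal projection $q\in\cA$. If $w$ is an $(\eps,Y)$-null frame, then $wq$ is $(\eps,Yq)$-null and $\nn{wq}^2=\tr q\in[1,m]$.

Fix $\delta$ with $\delta\sqrt m\le1/2$ and $C_1^2\delta^2\le c_0^3/4$. For $\eps\le\min\{\delta,1/4\}$, let $\mathcal U$ be the set of $\rho'$ with $3\int\min\{1,m|xq|/\delta\}\,d\rho'(x)<\eps$. Apply Lemma \ref{lem:round} to $wq$ and the subspace $\{0\}$. The resulting $u$ has at most $\eps n$ nonzero coordinates, and $1/4\le\nn u^2\le4m$. A given support carries at most $(C/(\delta\sqrt\eps))^{m\eps n}$ such lattice vectors. So there are at most $\exp(C\eps\log(1/\eps)n)$ triples $(u,I,y)$.

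Fix a triple. At least $n/2$ indices $i\in I$ lie outside the support of $u$, and for these the variables $(\cL u-y)_i$ are independent. By Lemma \ref{lem:crude}, each exceeds $c_0$ in norm with probability at least $c_0$. If $\nn{\cL u-y}_I\le C_1\delta$, at most $c_0n/4$ of them do so. By Hoeffding's inequality this has probability at most $e^{-c_0^2n/8}$. Taking $\eps$ small gives \eqref{eq:exclude}.

\medskip\noindent{\bf Case 2} ($F\not\subset E$). Now $\dim(E\cap F)\le f-1$, where $f=\dim F$. Fix $\eps=\min\{\kappa^2,1/(22m)\}$. For a small constant $\delta$ chosen below, let $\mathcal U$ be the set of $\rho'\in\mathcal U_0$ with
$$3\int\min\{1,m\dist(x,E)/\delta\}\,d\rho'(x)<\eps.$$
Apply Lemma \ref{lem:round} to $w$ and $E$, and put $I_0=\{i\in I:u_i\in E\}$. Then $|I_0^c|\le2\eps n$. For small $\delta$, \eqref{eq:lip} and \eqref{eq:local} give $\Psi_{u,I_0}^2\ge4\kappa^2-2\eps\ge\kappa^2$ on $\Sigma_r(F)$.

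Fix one of the $4^nn^{O(1)}$ choices of $(I,I_0,y)$, and condition on the entries of $Z$ outside $I_0\times I_0$. This determines the restriction $Y'$ to $I_0$ of the space
$$Y+\hat N\cA^n+Z\cA^{I_0^c},$$
where $\cA^{I_0^c}$ denotes the vectors supported on $I_0^c$. We have $\dim Y'\le3m\eps n$. For every $i$, the sum $\sum_{j\in I_0}Z_{ij}u_j$ lies in $F$. Thus $\nn{\cL u-y}_{I_0}\le C_1\delta$ forces $P_{F^\perp}u$ to lie within $C_1\delta$ of $P_{F^\perp}Y'$. Here the projection acts on each coordinate.

We count the $u$ with this property. The relevant bounded part of $P_{F^\perp}Y'$ has a $\delta$-net of size $(C/\delta)^{3m\eps n}$. For a point $h$ of the net, consider the $u\in\Lambda_\delta^n$ with $\nn u^2\le4m$, with $u_i\in E$ on $I_0$, and with $\nn{P_{F^\perp}u-h}_{I_0}\le(C_1+1)\delta$. Their number is at most
$$C^n\delta^{-m|I_0^c|}\prod_{i\in I_0}\ \sum_{x\in E\cap\Lambda_\delta}\exp\big(-|x|^2-\delta^{-2}|P_{F^\perp}x-h_i|^2\big).$$
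The kernel of $P_{F^\perp}$ on $E$ is $E\cap F$. Comparison with a Gaussian integral therefore bounds each sum by $C\delta^{-\dim(E\cap F)}$. In all there are at most $C^n\delta^{-(f-1+5m\eps)n}$ candidates $u$.

To each candidate with $\Psi_{u,I_0}\ge\kappa$ on $\Sigma_r(F)$, apply Lemma \ref{lem:ball} with the set $I_0$, $D=r$ and $\lambda=2\eps$. The total probability is at most
$$C^n\delta^{(f(1-6\eps)-(f-1)-5m\eps)n}\le C^n\delta^{(1-11m\eps)n}\le(C\sqrt\delta)^n.$$
A small enough $\delta$ gives \eqref{eq:exclude}.\qed

\subsection{Proof of Theorem \ref{thm:step2}}
Take $\eps,r,\kappa$ from Theorem \ref{thm:step1}, and set
$$\alpha=n^{-1/8},\qquad\lambda=\frac1{200pm(A+1)},\qquad\eps'=\min\{\eps,\lambda,\kappa^2/2\}.$$
It suffices to exclude $(\eps',Y)$-null frames $w$ that satisfy the conclusion of Step 1 but not that of Step 2. Given such a $w$, choose a violating pair $(\theta,H)$ with $|\theta|$ minimal. Let $D=2^kr$ satisfy $D\le|\theta|<2D$. Apply Lemma \ref{lem:round} with $E=\cA$ and
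$$\delta=\frac\alpha{4R\sqrt m\,D}.$$
By \eqref{eq:lip}, replacing $w$ by $u$ changes each $\Psi_{w,H'}$ by at most $\alpha/2$ on the ball of radius $2D$. By minimality, $\Psi_{u,I}(\theta')\ge\alpha/2$ for $r\le|\theta'|<D$. On $\Sigma_r(\cA)$ we have $\Psi_{u,I}\ge(\kappa^2-\eps')^{1/2}-\alpha/2\ge\kappa/2$. So Lemma \ref{lem:ball} applies to $u$ with $F=\cA$.

On the other hand, $\Psi_{u,H}(\theta_0)\le2\alpha$ for some $\theta_0$ in a fixed $n^{-1}$-net of $\Sigma_D(\cA)$. There are $4^nn^{O(1)}$ choices of $(D,\theta_0,H,I,y)$. For each, the number of possible $u$ is at most
$$e^{(4m+4)n}\sum_{u\in\Lambda_\delta^n}\exp\big(-n\nn u^2-n\alpha^{-2}\Psi_{u,H}(\theta_0)^2\big)\le C^n\delta^{-mn}\alpha^{n/(4p)},$$
by Lemma \ref{lem:count}. Since $\delta\ge n^{-A-1}$, the total probability is at most
$$C^n\delta^{-3m\lambda n}\alpha^{n/(4p)}\le C^nn^{(\frac3{200}-\frac1{32})n/p}\le e^{-n}.$$
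This proves the theorem.\qed

\section{Singularity of block matrices: proof of Theorem \ref{thm:lsv}}\label{sec:lsv}

We show that for each $B>0$ there is $A>0$ such that
\begin{equation}\label{eq:lsvL}
\P\big(\|\BL^{-1}\|\ge n^A,\ \cE\big)=O(n^{-B}).
\end{equation}
This implies Theorem \ref{thm:lsv}. Indeed, when $\|\BX_n\|_2\le Kn$, the triangular matrix \eqref{eq:tri} has Hilbert--Schmidt norm $O(\sqrt n)$. If $\mathbf D$ is its block diagonal part and $\mathbf U$ is the remainder, its inverse is
\begin{equation}\label{eq:inverse}
\sum_{k=0}^{d-1}(-\mathbf D^{-1}\mathbf U)^k\mathbf D^{-1}.
\end{equation}

\subsection{Reduction to a multilinear form}
Fix $i\in[n]$. Let $\cL'$ and $\BL'$ be the minors with block row and column $i$ deleted, and let $\cG$ and $\BG$ be their inverses. Put
$$\Gamma:=\sigma_1(\BG)\cdots\sigma_p(\BG),\qquad Q(x,y):=\sum_{j,k\ne i}x_j\cG_{jk}y_k^\sharp\quad(x,y\in\cA^{n-1}).$$
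Since $\cG_{kj}=\cG_{jk}^\sharp$, we have $Q(y,x)=Q(x,y)^\sharp$. Let $\mathbf x=(\cL_{ij})_{j\ne i}$. The first component of $\cL_{ii}-Q(\mathbf x,\mathbf x)$ is the Schur complement $\BT\in M_p$ of $\BL'$ in $\BL$.

\begin{lemma}\label{lem:schur}
On $\cE$, block row $i$ of $\BL^{-1}$ has norm at most $n^C\Gamma/|\det\BT|$.
\end{lemma}

\begin{proof}
List the index $i$ first. Let $\mathbf R$ be the first component of $\mathbf x$, viewed as a block row, and let $\BP=[\BI_p,-\mathbf R]\diag(\BI_p,\BG)$. Then $\BP\BL=[\BT,0]$, so the block row in question is $\BT^{-1}\BP$. By Cramer's rule its entries have the form $\det(\BP\mathbf C)/\det\BT$. Here $\mathbf C$ is block column $i$ of $\BL$, with one column replaced by a standard basis vector. Passing to $p$-th exterior powers gives
$$|\det(\BP\mathbf C)|\le n^C\prod_{l\le p}\max\{1,\sigma_l(\BG)\}.$$
It remains to note that $\sigma_l(\BG)\ge(Kn)^{-1/2}$.
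\end{proof}

Write $\det_1$ for the determinant of the first component of an element of $\cA$. Given $\cL'$ and $\cL_{ii}$, the quantity $\det\BT$ is a polynomial in $\mathbf x$ of degree at most $2p$. Its part of degree $2p$ is $(-1)^p\det_1Q(\mathbf x,\mathbf x)$. Let $\Delta(x^1,\dots,x^{2p})$ be the coefficient of $t_1\cdots t_{2p}$ in
$$\det\nolimits_1Q\Big(\sum_lt_lx^l,\sum_lt_lx^l\Big).$$
This is a complex multilinear form, and $\Delta(x,\dots,x)=(2p)!\det_1Q(x,x)$.

\begin{lemma}\label{lem:large}
There are $e^1,\dots,e^{2p}\in\cA^{n-1}$, depending only on $\cL'$, such that $|\Delta(e^1,\dots,e^{2p})|\ge n^{-C}\Gamma$. Each $e^l$ has a single nonzero coordinate, of norm one.
\end{lemma}

\begin{proof}
By multilinearity, it suffices to find $x$ with $\sum|x_j|^2\le2p$ and $|\det_1Q(x,x)|\ge c\Gamma$.

In type (I), the first component of $Q(x,x)$ is $\mathbf R_1\BG\mathbf R_2^\tp$, where $\mathbf R_1,\mathbf R_2$ are the two components of $x$. We choose them from the leading $p$ left and right singular vectors of $\BG$.

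In type (II), view $x$ as a matrix with $p$ rows. Then $Q(x,x)=x\tilde\BG x^\tp J$, where $\tilde\BG=\BG(\BI\otimes J^{-1})$ is symmetric or skew-symmetric together with $J$. By the Takagi factorization and its skew-symmetric analogue \cite[Section 4.4]{HJ}, $\tilde\BG=V\Xi V^\tp$ with $V$ unitary. The matrix $\Xi$ is diagonal in the first case, and a direct sum of $2\times2$ skew-symmetric blocks in the second. We order its entries by decreasing modulus. In the second case $p$ is even, because $J$ is invertible. So in both cases the first $p$ rows of $V^*$ give an $x$ with $|\det(x\tilde\BG x^\tp)|=\sigma_1(\tilde\BG)\cdots\sigma_p(\tilde\BG)\ge c\Gamma$.
\end{proof}

\subsection{Decoupling}
Split $[n]\setminus\{i\}$ into nearly equal parts $H_1,\dots,H_{2p}$. Let $\mathbf x'$ be an independent copy of $\mathbf x$. Let $y^l$ equal $\mathbf x-\mathbf x'$ on $H_l$ and zero elsewhere. The $y^l$ are independent of one another and of $(\cL',\cL_{ii})$. Conditionally on $(\cL',\cL_{ii})$, for every $t>0$,
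\begin{equation}\label{eq:dec}
\P(|\det\BT|<t)^{4^p}\le\P\big(|\Delta(y^1,\dots,y^{2p})|<4^pt\big).
\end{equation}
To see this, consider the $4^p$ vectors that agree on each $H_l$ with either $\mathbf x$ or $\mathbf x'$. By $2p$ applications of the Cauchy--Schwarz inequality, the left side is at most the probability that $|\det\BT|<t$ at all of them. The alternating sum of these values is a $2p$-fold difference of the polynomial, and so equals $\pm\Delta(y^1,\dots,y^{2p})$.

\subsection{Randomizing one argument at a time}
Let $\cE'\supset\cE$ be the event $\|\BL'\|_2^2\le Kn$. For $0\le l\le2p$, put
$$\Delta_l:=\Delta(y^1,\dots,y^l,e^{l+1},\dots,e^{2p}).$$

\begin{lemma}\label{lem:replace}
For fixed $B_1>0$ and $1\le l\le2p$,
$$\P\big(|\Delta_l|<n^{-B_1-1}|\Delta_{l-1}|,\ \cE'\big)=O(n^{-B_1}).$$
\end{lemma}

\begin{proof}
Let $x^k=y^k$ for $k<l$ and $x^k=e^k$ for $k>l$, and regard $\Delta$ as a function $\phi(x)$ of its $l$-th argument. Expanding the determinant shows that $\phi(x)$ is a sum of complex linear functionals of the $Q(x,x^k)$ and of the $Q(x^k,x)=Q(x,x^k)^\sharp$. Every complex linear functional on $\cA$ has the form $\tr(\,\cdot\,\beta)$. Hence there are $\beta_k\in\cA$, independent of $x$, such that
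$$\phi(x)=\tr\sum_jx_jv_j,\qquad v=\cG\sum_{k\ne l}(x^k)^\sharp\beta_k.$$
Here $\sharp$ is applied to each coordinate.

Let $Y=\sum_{k<l}(y^k)^\sharp\cA$, and let $H_0$ be the union of the supports of $e^1,\dots,e^{2p}$. Then $v$ lies in the right $\cA$-module $\mathcal W=\cG(Y+\cA^{H_0})$. In each component, $\mathcal W$ consists of all $p(n-1)\times p$ matrices with columns in a certain complex subspace. That subspace has dimension at least $p$, since $H_0\ne\emptyset$. Choose in it $p$ orthogonal vectors whose span contains the columns of $v$. After normalization we obtain
$$v=w\beta,\qquad\beta\in\cA,\qquad w\in\mathcal W\text{ a frame}.$$
Both $w$ and $\beta$ are functions of $\cL',y^1,\dots,y^{l-1}$. As $|H_0|\le2p$, the frame $w$ is $(\eps',Y)$-null for $\cL'$, for any fixed $\eps'$.

The space $Y$ is independent of $\cL'$. We may therefore condition on it and apply Theorem \ref{thm:step2} to $\cL'$ with $A=B_1+1$. On $\cE'$, outside an event of probability $O(e^{-cn})$, the frame $w$ satisfies its conclusion. Condition on such a value of $(\cL',y^1,\dots,y^{l-1})$.

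We have $|\Delta_{l-1}|=|\phi(e^l)|\le\sqrt n\,|\beta|$, so we may assume $\beta\ne0$. Also,
$$\operatorname{Re}\Delta_l=-n^{-1/2}\ip{\beta^*}S,\qquad S=\sum_{j\in H_l}\zeta_jw_j,$$
where the $\zeta_j$ are independent and distributed as $\tilde\zeta^\pm$. With $F=\R\beta^*$ and $\delta=n^{-B_1}$, the event in the lemma thus implies $|P_FS|<\delta$. By Lemma \ref{lem:fourier} and the conclusion of Step 2 for $H_l$, its probability is at most
$$C\big(\P(|g|<2r\delta)+e^{-cn^{3/4}}+\P(|g|>cn)\big)=O(\delta).\qedhere$$
\end{proof}

Take $B_1=4^p(B+1)$. By Lemmas \ref{lem:large} and \ref{lem:replace}, there is $A_1$ with $\P(|\Delta_{2p}|<n^{-A_1}\Gamma,\ \cE')=O(n^{-B_1})$. Both $\Gamma$ and $\cE'$ depend only on $\cL'$. So \eqref{eq:dec} and Jensen's inequality give
$$\P\big(|\det\BT|<4^{-p}n^{-A_1}\Gamma,\ \cE'\big)=O(n^{-B-1}).$$
Lemma \ref{lem:schur} and a union bound over $i$ yield \eqref{eq:lsvL}.\qed

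\section{Universality of random block matrices: proofs of Theorems \ref{thm:main} and \ref{thm:poly}}\label{sec:univ}

We use Girko's Hermitization in the following form.

\begin{lemma}[Lemma 4.3 of \cite{BC}]\label{lem:girko}
Let $\BA_n$ be random square matrices, and let $\nu_z$ be deterministic probability measures on $[0,\infty)$. Suppose that for almost every $z$, almost surely, $\nu_{\BA_n-z\BI}\to\nu_z$ and $\log$ is uniformly integrable with respect to these measures as $n\to\infty$. Then $\mu_{\BA_n}$ converges almost surely to the probability measure $\mu$ satisfying $\int\log|\lambda-z|\,d\mu(\lambda)=\int\log t\,d\nu_z(t)$ for almost every $z$.
\end{lemma}

The first hypothesis is verified in Appendix \ref{app}. For the second we need one more estimate.

\subsection{Intermediate singular values}

\begin{lemma}\label{lem:inter}
Let $\eps$ be as in Theorem \ref{thm:step1}. On $\cE$, outside an event of probability $O(e^{-c\sqrt n})$,
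$$\sigma_{pn-2pk}(\BL)\ge ck/n\qquad\text{for all }\sqrt n\le k\le\eps n/2.$$
\end{lemma}

\begin{proof}
Fix $k$ and $i\le n-k$. Consider the equations
$$w_i=0,\qquad(\cL w)_j=0\quad(j\le n-k,\ j\ne i).$$
Their solutions do not depend on block row or column $i$. In each component, the allowed columns form a complex space of dimension at least $pk$. So we may choose solutions $w^1,\dots,w^k$, depending only on the minor $\cL'$, which are frames and whose first components together form $\sqrt n\,V$ for a $pn\times pk$ isometry $V$.

These frames are $(\eps,\{0\})$-null. At the cost of an event of probability $O(e^{-cn})$ within $\cE$, we may condition on a value of $\cL'$ for which all of them satisfy the conclusion of Step 1.

Fix a unit vector $h\in\C^p$, and let $V_j$ be the $j$-th block row of $V$. Let $\zeta_j$ be the first component of $Z_{ij}$. Let $\chi_j$ be the first component of $\chi^+$ if $j>i$, and of $\chi^-$ if $j<i$. Use the bound $\Psi_{w^l}(\theta)\ge\kappa$ at the point $\theta$ with first component $rhh^*$ and, in type (I), second component zero. Since $\sin^2t\le t^2$, summing over $l$ gives
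\begin{equation}\label{eq:var}
\sum_{j\ne i}\E\|h^*\chi_jV_j\|^2\ge k\kappa^2/r^2.
\end{equation}
If $\BL_i$ is block row $i$ of $\BL$, then $h^*\BL_iV=-n^{-1/2}(S-y)$, where $S=\sum_{j\ne i}h^*\zeta_jV_j$ and $y$ is deterministic. Let $g$ be standard Gaussian in $\C^{pk}=\R^{2pk}$. As in Lemma \ref{lem:fourier},
$$\E e^{-2\|S-y\|^2/R^2}\le\E e^{-\Phi(g)^2},\qquad\Phi(g)^2:=\sum_{j\ne i}\E_{\chi}\sin^2\big(\ip g{h^*\chi_jV_j}/R\big).$$
We have $|\ip g{h^*\chi_jV_j}|\le R\|gV_j^*\|$ and $\sum_j\|gV_j^*\|^2=\|g\|^2$, so $\Phi$ is $1$-Lipschitz. Since $\|h^*\chi_jV_j\|\le R$, \eqref{eq:var} gives $\E\Phi(g)^2\ge ck$. Gaussian concentration now shows that $\E e^{-\Phi(g)^2}=O(e^{-ck})$. By Markov's inequality,
\begin{equation}\label{eq:dist}
\|h^*\BL_iV\|\ge c\sqrt{k/n}
\end{equation}
with probability $1-O(e^{-ck})$. On $\cE$ we have $\|\BL\|\le\sqrt{Kn}$. A union bound over $i$, $k$ and an $n^{-2}$-net of vectors $h$ therefore gives \eqref{eq:dist} for all $i$, $k$ and $h$.

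Let $\tilde\BL$ consist of the first $n-k$ block rows of $\BL$. All of these except the $i$-th annihilate $V$. So \eqref{eq:dist} shows that each scalar row of $\tilde\BL$ is at distance at least $c\sqrt{k/n}$ from the span of the others. The negative second moment identity \cite[Lemma A.4]{TV} states that the inverse squares of these distances sum to $\sum_l\sigma_l(\tilde\BL)^{-2}$. Hence $pk\,\sigma_{pn-2pk}(\tilde\BL)^{-2}\le Cn^2/k$. Finally, $\sigma_l(\BL)\ge\sigma_l(\tilde\BL)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Call a sequence of matrices $\BA_n$ of size at most $dn$ \emph{tame} if, for some $C\ge d$ and all large $n$,
$$\sigma_1(\BA_n)\le n^C,\qquad\sigma_l(\BA_n)\le(Cn/l)^C\quad\text{for }l\ge C\sqrt n.$$
A sequence with $\|\BA_n\|_2^2=O(n)$ is tame. Sums and products of tame sequences are tame, by the inequalities $\sigma_{2l-1}(\BA+\BA')\le\sigma_l(\BA)+\sigma_l(\BA')$ and $\sigma_{2l-1}(\BA\BA')\le\sigma_l(\BA)\sigma_l(\BA')$.

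Fix $z$ as in Section \ref{sec:approach}. By the strong law of large numbers, almost surely $\|\BM_n-z\BI\|_2^2\le Cn$ for all large $n$, with $C$ deterministic. In particular, for a suitable $K$, the event $\cE$ eventually holds for each diagonal block $\BL$. By \eqref{eq:lsvL} with $B=2$, Lemma \ref{lem:inter} and the Borel--Cantelli lemma, each sequence $\BL^{-1}$ is almost surely tame. By \eqref{eq:inverse}, so is $(\BM_n-z\BI)^{-1}$. As $\BM_n-z\BI$ is tame too, almost surely
$$\int\log^2t\,d\nu_{\BM_n-z\BI}(t)\le\frac{C\log^2n}{\sqrt n}+\frac Cn\sum_{l\le dn}\log^2\frac{Cn}l=O(1).$$
Thus $\log$ is uniformly integrable. By Lemmas \ref{lem:girko} and \ref{lem:sv}, $\mu_{\BM_n}$ converges almost surely to the measure with logarithmic potential $U_{a+\fx}$, which is $\mu_{a+\fx}$.\qed

\subsection{Proof of Theorem \ref{thm:poly}}
We use the cyclic linearization known from products of random matrices \cite{BJW}. Write $P$ as a sum of $t$ monomials with coefficients, and pad them with the letter $1$ to a common length $\ell\ge2$. Define $t\times t$ matrices $T_1,\dots,T_\ell$ as follows. The first row of $T_1$ lists the first letters, multiplied by the coefficients. For $1<j<\ell$, the diagonal of $T_j$ lists the $j$-th letters. The first column of $T_\ell$ lists the last letters. All other entries vanish, so $T_1\cdots T_\ell=\diag(P,0,\dots,0)$. Let $M$ be the matrix of size $d=\ell t$ with $T_j$ in block position $(j,j+1)$, indices taken modulo $\ell$, and zeros elsewhere.

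Evaluated at the $n^{-1/2}\BY_j$, the matrix $M$ takes the form $\BI_n\otimes a+n^{-1/2}\BX_n$ after a permutation. We check condition {\bf C1}. Covariances and real spans both add over independent centered summands, so we may consider one $\BY_j$ at a time.
\begin{itemize}
\item An iid matrix contributes a pair $(\eta a_1+\overline{\eta'}a_2,\ \eta'a_1+\bar\eta a_2)$, with $\eta,\eta'$ iid and $a_1,a_2\in M_d$ fixed. This pair is exchangeable. Its diagonal version is obtained by setting $\eta'=\eta$, and lies in its real span.
\item A Wigner matrix contributes $(\eta a_1,\bar\eta a_1)$. This satisfies (ii). It satisfies (iii) because the support of $\eta$ has real span $\R$ or $\C$, and the diagonal is real.
\end{itemize}
By \eqref{eq:cov}, $a+\fx$ has the $*$-distribution of $M$ evaluated at $(y_1,\dots,y_k)$. So Theorem \ref{thm:main} gives convergence of the ESD of $M$ to the Brown measure of this evaluation.

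For $z\ne0$, multiplication by unipotent triangular matrices reduces $z-M$ to $\diag(z-z^{1-\ell}P,z,\dots,z)$. The Fuglede--Kadison determinant $\exp\tau(\log|\cdot|)$ is multiplicative and equals one on such matrices. So for matrices and operators alike,
$$d\,U_M(z)=(d-\ell)\log|z|+U_P(z^\ell).$$
It follows that the image of $\mu_M$ under $z\mapsto z^\ell$ is $(1-1/t)\delta_0+\mu_P/t$. Convergence of $\mu_M$ therefore implies that of $\mu_P$.\qed

\appendix

\section{The limiting singular value distribution}\label{app}

We first construct $\fx$. Let $v\in\C^{2d^2}$ have the coordinates $(\xi_{st}+\overline{\xi'_{st}})/2$ and $(\xi_{st}-\overline{\xi'_{st}})/(2\ii)$. One and the same complex linear map sends $v$ to $\xi$ and $\bar v$ to $\xi'$. Exchanging $\xi$ and $\xi'$ replaces $v$ by $\bar v$, and by condition (ii) it leaves $\E vv^*$ unchanged. So $\E vv^*$ is real. Consequently $v$ is the image, under a real matrix, of a centered vector $\eta$ with $\E\eta\eta^*=\BI$. Thus there are $a_k\in M_d$ with
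$$\xi=\sum_k\eta_ka_k,\qquad\xi'=\sum_k\bar\eta_ka_k.$$
If the $\mathfrak s_k$ are free standard semicircular variables, then $\fx=\sum_ka_k\otimes\mathfrak s_k$ satisfies \eqref{eq:cov}.

\begin{lemma}\label{lem:sv}
For each $z\in\C$, almost surely $\nu_{\BM_n-z\BI}$ converges to the distribution of $|a+\fx-z|$.
\end{lemma}

\begin{proof}
We use two standard facts about $N\times N$ matrices \cite[Appendix A]{BS}. First, the distribution functions of $\nu_\BA$ and $\nu_{\BA'}$ differ by at most $\rank(\BA-\BA')/N$. Second, $\sum_l|\sigma_l(\BA)-\sigma_l(\BA')|^2\le\|\BA-\BA'\|_2^2$.

By the first fact we may delete $\BN_n$. By the second and the strong law of large numbers, we may delete the $x_{ii}$. Then $\BX_n=\sum_k\mathbf W_k\otimes a_k$, where the $\mathbf W_k$ are Hermitian and the vectors $(\mathbf W_k(i,j))_k$, $i<j$, are iid copies of $\eta$. Truncating, centering and orthonormalizing $\eta$ gives a bounded centered function of $\eta$ with identity covariance, arbitrarily close to $\eta$ in $L^2$. The claimed limit does not change under this replacement. So, by the second fact and the strong law again, we may assume that $\eta$ is bounded.

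Expand $n^{-1-l/2}\,\E\tr(\mathbf W_{k_1}\cdots\mathbf W_{k_l})$ over closed walks. Distinct edges carry independent centered variables. As in Wigner's argument, the only walks that survive in the limit traverse each edge of a tree once in each direction. Each such edge contributes $\E\eta_k\bar\eta_{k'}=\delta_{kk'}$. The limit is therefore the number of noncrossing pairings that respect the labels, which is $\tau(\mathfrak s_{k_1}\cdots\mathfrak s_{k_l})$. Since $\fx$ is bounded, the method of moments shows that $\E\nu_{\BM_n-z\BI}$ has the stated limit.

Finally, the $n$ families $(x_{ij},x_{ji})_{j<i}$ are independent, and changing one of them is a perturbation of rank at most $2d$. By the first fact and the bounded differences inequality, each value of the distribution function deviates from its mean by more than $t$ with probability at most $2e^{-cnt^2}$. The Borel--Cantelli lemma completes the proof.
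\end{proof}

\end{document}
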